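# The curvature-dimension condition and Bochner's inequality on non-Hilbertian and branching metric measure spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erbar, Kuwada and Sturm proved that the Lagrangian and Eulerian curvature-dimension conditions agree on infinitesimally Hilbertian spaces. We prove such an equivalence with no Hilbertianity and no non-branching assumption. The entropic and the reduced curvature-dimension conditions coincide on every metric measure space. They are characterized, together with regularity properties that they imply, by each of the following: a two-point Bochner inequality, a space-time expansion bound for the nonlinear heat flow, and the Bakry–Ledoux gradient estimate.

## 1. Introduction

On a Riemannian manifold with Ricci curvature at least $K$ and dimension at most $N$, Bochner's inequality reads
$$\tfrac12\Delta|\nabla u|^2-\langle\nabla u,\nabla\Delta u\rangle\ge K|\nabla u|^2+\tfrac1N(\Delta u)^2. \tag{1.1}$$
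The **curvature-dimension condition** $\mathrm{CD}(K,N)$ of Sturm and Lott–Villani [St, LV] expresses the same bounds through optimal transport. So do its reduced variant $\mathrm{CD}^*(K,N)$ [BS] and its entropic variant $\mathrm{CD}^e(K,N)$ [EKS].

Building on the case $N=\infty$ [AGS3, AGS4], Erbar, Kuwada and Sturm [EKS, Thm. 7] showed that $\mathrm{CD}^*(K,N)$, $\mathrm{CD}^e(K,N)$, an expansion bound for the heat flow, the gradient estimate of Bakry–Ledoux [BL] and a weak form of (1.1) are equivalent. Besides a regularity assumption, they require the space to be **infinitesimally Hilbertian**, that is, to have a linear heat flow. For the equivalence of the first two conditions alone, they require it to be **essentially non-branching**.

To our knowledge, the later extensions keep one of these hypotheses or assume smoothness. The characterizations in [AMS, Ku, BGGK] concern linear heat flows. Cavalletti–Milman [CM] and Li [Li] proved that $\mathrm{CD}^*(K,N)$ implies $\mathrm{CD}(K,N)$ on essentially non-branching spaces. Ohta and Sturm [OS2] proved Bochner's inequality and gradient estimates on smooth, strongly convex Finsler manifolds. Here we remove both hypotheses. Throughout, $K\in\mathbb R$, $N\in(1,\infty)$, and the reference measure has full support.

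**Theorem 1** (Theorem 3.4). *On every metric measure space, $\mathrm{CD}^e(K,N)$ and $\mathrm{CD}^*(K,N)$ are equivalent.*

The first term in (1.1) has no evident meaning when the tangent norms are not twice differentiable. We therefore integrate (1.1) along a transport. Let $\mathcal E^\pm(\rho,\varphi)$ be the one-sided derivatives of the Cheeger energy at $\varphi$ in direction $\rho$. On a manifold both equal $-\int\rho\,\Delta\varphi$.

**Theorem 2** (Theorem 4.1). *A $\mathrm{CD}^e(K,N)$ space satisfies the **two-point Bochner inequality** $\mathrm{BE}_2(K,N)$: for all probability measures $\mu_i=\rho_im$ with compactly supported Lipschitz densities, every Kantorovich pair $(\varphi,\psi)$ for $(\mu_0,\mu_1)$, and all $a,b>0$,*
$$b^2\mathcal E^+(\rho_1,\psi)-a^2\mathcal E^-(\rho_0,\varphi)\ge K\,\frac{a^2+ab+b^2}{3}\,W_2^2(\mu_0,\mu_1)-N(b-a)^2. \tag{1.2}$$

To see the link with (1.1), take a smooth Wasserstein geodesic $(\mu_r)$ with velocity potentials $\varphi_r$ and put $p(r)=-\int\Delta\varphi_r\,d\mu_r$. Then (1.1) gives $p'\ge KW_2^2+p^2/N$, hence $(w^2p)'\ge KW_2^2w^2-Nw'^2$ for every $w$. An affine $w$ yields (1.2). For $a=b$ this is the quadratic case of the five gradients inequality [DMSV, DMR].

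Wasserstein contraction of the heat flow $H_t$ fails already on normed spaces [OS1]. Its Kantorovich dual, however, survives.

**Theorem 3** (Theorem 4.2). *A $\mathrm{CD}^e(K,N)$ space satisfies the **expansion bound** $\mathrm{EX}(K,N)$: if $f,g\in L^2(m)$, $C\ge0$ and $g(y)-f(x)\le\frac12d^2(x,y)+C$ a.e., then for all $s,t>0$,*
$$H_tg(y)-H_sf(x)\le\tfrac12e^{-K\tau}d^2(x,y)+N\,\frac{1-e^{-K\tau}}{K\tau}\,(\sqrt t-\sqrt s)^2+C\quad\text{a.e.}, \tag{1.3}$$
*where $\tau=\frac23(t+\sqrt{st}+s)$. In particular, $\operatorname{Lip}(H_tf)\le e^{-Kt}\operatorname{Lip}(f)$.*

For $K=0$, such quotients are read as limits. For linear flows, (1.3) is dual to the bound in [EKS, Prop. 2.22] and [Ku], and the case $s=t$ is the commutation inequality of [BGL].

Let $DH_t(f)[h]$ be the set of weak $L^2$ limit points of $(H_tf-H_t(f-\varepsilon h))/\varepsilon$ as $\varepsilon\downarrow0$. It is nonempty because $H_t$ is a contraction, and it equals $\{H_th\}$ when $H_t$ is linear.

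**Theorem 4** (Theorem 4.3). *A $\mathrm{CD}^e(K,N)$ space satisfies the **Bakry–Ledoux estimate** $\mathrm{BL}(K,N)$: for every compactly supported Lipschitz $f$, every $t>0$ at which $s\mapsto H_sf\in L^2$ is differentiable, and every $w\in DH_t(f)[|\nabla f|_w^2]$,*
$$|\nabla H_tf|_w^2+\frac{4Kt^2}{N(e^{2Kt}-1)}\,|\Delta H_tf|^2\le e^{-2Kt}\,w\quad\text{a.e.} \tag{1.4}$$

The constants are those of [EKS, Thm. 4.3]. The converse implications hold as well.

**Theorem 5** (Summary). *For a metric measure space $(X,d,m)$ the following are equivalent:*

1. $\mathrm{CD}^*(K,N)$;
2. $\mathrm{CD}^e(K,N)$;
3. *Assumption 2.1 and* $\mathrm{BE}_2(K,N)$;
4. *Assumption 2.1 and* $\mathrm{EX}(K,N)$;
5. *Assumption 2.1 and* $\mathrm{BL}(K,N)$.

*In particular, all of them hold on every $\mathrm{CD}(K,N)$ space.*

*Remark.* Assumption 2.1 adds two requirements to [EKS, Assumption 4.2]: properness, and equality of slope and weak gradient for Lipschitz functions. Both are necessary for (1) and (2). The Evolution Variational Inequality of [EKS] cannot join the list, since it forces Hilbertianity. We do not decide whether $\mathrm{CD}^*(K,N)$ implies $\mathrm{CD}(K,N)$ on branching spaces when $K\neq0$.

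**Organization of the article.** Section 2 collects the tools. In Section 3 we compare the Laplacian of a Kantorovich potential with the Jacobian of the transport and deduce Theorem 1. Section 4 proves the cycle (2)⇒(3)⇒(4)⇒(5)⇒(3)⇒(2).

## 2. Calculus and optimal transport on metric measure spaces

### 2.1. Curvature-dimension conditions

Let $(X,d)$ be complete and separable, and let $m$ be a locally finite Borel measure with full support. We write $\mathrm{Lip}_c$ for the Lipschitz functions with bounded support, and $\mathscr P_c$ for the absolutely continuous probability measures with bounded support.

Let $\mathfrak s_\kappa,\mathfrak c_\kappa$ solve $u''+\kappa u=0$ with initial data $(0,1)$ and $(1,0)$. For $z=\kappa\theta^2<\pi^2$ put
$$\sigma^{(t)}_\kappa(\theta)=\frac{\mathfrak s_\kappa(t\theta)}{\mathfrak s_\kappa(\theta)},\qquad \mathsf A_\kappa(\theta)=\frac{\theta}{\mathfrak s_\kappa(\theta)},\qquad \mathsf B_\kappa(\theta)=\frac{\theta\,\mathfrak c_\kappa(\theta)}{\mathfrak s_\kappa(\theta)},$$
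and put $\sigma_\kappa^{(t)}(\theta)=\infty$ otherwise. Then $\sigma^{(t)}=t\mathsf A+o(t)$, $\sigma^{(1-t)}=1-t\mathsf B+o(t)$ and $\sigma_\kappa^{(1/2)}(\theta)=1/(2\mathfrak c_\kappa(\theta/2))$. Euler's formulas give
$$\mathsf A=\prod_{j\ge1}\Big(1-\frac z{\pi^2j^2}\Big)^{-1},\qquad \mathsf B=1-2\sum_{j\ge1}\frac z{\pi^2j^2-z}.$$
So $\log\mathsf A$ is increasing and convex in $z$, while $\mathsf B$ is decreasing and concave. In particular,
$$\mathsf A\ge1+z/6,\qquad\mathsf B\le1-z/3,\qquad\text{with equality up to }O(z^2). \tag{2.1}$$

Set $U_N=\exp(-\mathrm{Ent}/N)$ and $M_N(\mu)=\int\rho^{1-1/N}dm$, where $\rho m$ is the absolutely continuous part of $\mu$. The functional $M_N$ is weakly upper semicontinuous on measures supported in a fixed compact set [St].

The condition $\mathrm{CD}^e(K,N)$ asks that any $\mu_0,\mu_1\in\mathscr P_2(X)$ of finite entropy be joined by a geodesic with
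$$U_N(\mu_t)\ge\sigma^{(1-t)}_{K/N}(\theta)U_N(\mu_0)+\sigma^{(t)}_{K/N}(\theta)U_N(\mu_1),\qquad\theta=W_2(\mu_0,\mu_1).$$
The condition $\mathrm{CD}^*(K,N)$ asks that any $\mu_0,\mu_1\in\mathscr P_c$ admit an optimal coupling $q$ and a geodesic in $\mathscr P_c$ such that, for all $N'\ge N$,
$$M_{N'}(\mu_t)\ge\int\Big[\sigma^{(1-t)}_{K/N'}(d)\,\rho_0(x)^{-1/N'}+\sigma^{(t)}_{K/N'}(d)\,\rho_1(y)^{-1/N'}\Big]dq(x,y). \tag{2.2}$$
Both conditions become weaker as $K$ decreases or $N$ increases. For $K>0$ both give $\operatorname{diam}X\le\pi\sqrt{N/K}$ [EKS, BS].

### 2.2. Calculus and heat flow

We denote the local Lipschitz constant by $|\nabla f|$, the minimal weak upper gradient by $|\nabla f|_w$, and the Cheeger energy by $\mathrm{Ch}(f)=\frac12\int|\nabla f|_w^2dm$.

**Assumption 2.1.**

- (a) $X$ is proper and geodesic, and $\int e^{-c\,d^2(o,\cdot)}dm<\infty$ for a point $o$ and all $c>0$.
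- (b) $|\nabla f|_w=|\nabla f|$ a.e. for every locally Lipschitz $f$.
- (c) Every $f\in W^{1,2}$ with $|\nabla f|_w\le1$ has a 1-Lipschitz representative.

**Proposition 2.2.** *Each of $\mathrm{CD}^e(K,N)$ and $\mathrm{CD}^*(K,N)$ implies Assumption 2.1.*

*Proof.* The Bishop–Gromov inequalities in [EKS, Prop. 3.6, Rem. 3.8] and [BS] give (a) and doubling on bounded scales. Both conditions imply $\mathrm{CD}(K,\infty)$ [EKS, Rem. 3.19], hence a local $(1,1)$-Poincaré inequality [Ra, Thm. 1.2]. Doubling and Poincaré imply (b) by [Ch, Thm. 6.1]; the various notions of minimal gradient agree by [AGS1].

By [Ra, Thm. 1.3], the normalized restrictions of $m$ to $B_r(x)$ and $B_r(y)$ are joined by a geodesic with uniformly bounded densities. It lifts to a test plan. So if $|\nabla f|_w\le1$, the averages of $f$ on the two balls differ by at most $d(x,y)+2r$. Lebesgue's differentiation theorem gives (c). ∎

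**From now on Assumption 2.1 is in force.** We use the following facts from [AGS2, Br].

- $\mathrm{Lip}_c$ is dense in energy in $W^{1,2}$.
- The weak gradient is local, convex and lower semicontinuous. For Lipschitz functions it is a.e. at most the descending slope.
- The $L^2$ gradient flow $H_t$ of $\mathrm{Ch}$ is positively homogeneous, contracts $L^2$ and $L^\infty$ distances, and is the limit of the implicit Euler scheme.
- The curve $t\mapsto H_tf$ is locally Lipschitz on $(0,\infty)$, uniformly for $f$ bounded in $L^2$. Its right derivative is $\Delta H_tf$, and
$$\tfrac12\|H_tf-h\|^2-\tfrac12\|f-h\|^2\le t\big(\mathrm{Ch}(h)-\mathrm{Ch}(H_tf)\big)\quad\text{for all }h\in L^2. \tag{2.3}$$

Following [Gi], for $r\in\mathrm{Lip}_c$ and locally Lipschitz $\varphi$ we put
$$D^\pm r(\nabla\varphi)=\lim_{\varepsilon\to0^\pm}\frac{|\nabla(\varphi+\varepsilon r)|^2-|\nabla\varphi|^2}{2\varepsilon},\qquad\mathcal E^\pm(r,\varphi)=\int D^\pm r(\nabla\varphi)\,dm.$$
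At each point $f\mapsto|\nabla f|$ is a seminorm. Hence these expressions are positively homogeneous in each argument, and $D^\pm r(\nabla(-\varphi))=-D^\mp r(\nabla\varphi)$. Also $D^\pm F(r)(\nabla\varphi)=F'(r)D^\pm r(\nabla\varphi)$ for nondecreasing $F\in C^1$. Convexity gives
$$D^+r(\nabla\varphi)\le\tfrac12|\nabla(\varphi+r)|^2-\tfrac12|\nabla\varphi|^2\le D^-r(\nabla(\varphi+r)). \tag{2.4}$$

Let $Q_tf(y)=\inf_x[f(x)+d^2(x,y)/2t]$ be the Hopf–Lax semigroup.

**Lemma 2.3.** *Let $f$ be bounded and Lipschitz.*

*(i) Let $f_n\to f$ in $L^2_{\rm loc}$ be uniformly bounded and equi-Lipschitz, and let $t_n\downarrow0$. For bounded $g\ge0$ with compact support,*
$$\liminf_n\int g\,\frac{f_n-Q_{t_n}f_n}{t_n}\,dm\ge\frac12\int g|\nabla f|^2dm.$$

*(ii) $(f-Q_tf)/t\to\frac12|\nabla f|^2$ in $L^2_{\rm loc}$ as $t\downarrow0$.*

*Proof.* The Hamilton–Jacobi inequality [AGS2, Sec. 3] gives $(f_n-Q_tf_n)/t\ge\frac12\int_0^1|\nabla Q_{rt}f_n|^2dr$. Lower semicontinuity and Fatou's lemma prove (i). The quotients in (ii) are uniformly bounded, and their pointwise upper limit is at most $\frac12|\nabla f|^2$ by the definition of $Q_t$. Together with (i) this proves (ii). ∎

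### 2.3. Kantorovich pairs

Let $\mu_0,\mu_1$ be compactly supported probability measures. A *Kantorovich pair* for them consists of locally Lipschitz $\varphi,\psi$ with
$$\psi(y)-\varphi(x)\le\tfrac12d^2(x,y)\ \text{ on }\operatorname{supp}\mu_0\times\operatorname{supp}\mu_1,\qquad\int\psi\,d\mu_1-\int\varphi\,d\mu_0=\tfrac12W_2^2(\mu_0,\mu_1).$$
The *contact set* $\Gamma$ is the compact subset of $\operatorname{supp}\mu_0\times\operatorname{supp}\mu_1$ where equality holds. A measure on $\Gamma$ is optimal between its marginals, and every optimal coupling of those marginals is again concentrated on $\Gamma$.

We may replace $\psi$ by $\min_{x\in\operatorname{supp}\mu_0}[\varphi(x)+\frac12d^2(x,\cdot)]$, truncated at a high level, and then $\varphi$ by $\sup_y[\psi(y)-\frac12d^2(\cdot,y)]$. The new pair is bounded and Lipschitz, satisfies the inequality on all of $X\times X$, and is unchanged on the supports. By locality, this affects none of the quantities below.

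The next lemma is the metric Brenier theorem of [AGS2] together with a standard crossing argument.

**Lemma 2.4.** *(i) For a.e. $x$ we have $d(x,y)=|\nabla\varphi|(x)$ whenever $(x,y)\in\Gamma$. The symmetric statement holds for $\psi$.*

*(ii) Let $\gamma,\gamma'$ be geodesics with endpoints in $\Gamma$, and let $\gamma_t=\gamma'_t$ for some $t\in(0,1)$. Then they have equal length, and $(\gamma'_0,\gamma_1)\in\Gamma$.*

*Proof.* (i) We have $\varphi(x')-\varphi(x)\ge\frac12d^2(x,y)-\frac12d^2(x',y)$ for all $x'$. So the descending slope at $x$ is at most $d(x,y)$. Moving $x'$ along a geodesic to $y$ gives $|\nabla\varphi|(x)\ge d(x,y)$. By Assumption 2.1(b), the two slopes agree a.e.

(ii) If $l,l'$ are the lengths, then
$$l^2+l'^2\le d^2(\gamma_0,\gamma_1')+d^2(\gamma_0',\gamma_1)\le l^2+l'^2-2t(1-t)(l-l')^2.$$
So equality holds throughout. ∎

We shall twice minimize over chains of measures, as is done for congested transport in [LS]. Here are the optimality conditions.

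**Lemma 2.5.** *Let $\nu_0,\nu_{n+1}$ be probability measures on a closed ball $O$, and let $\ell_0,\dots,\ell_n>0$ have sum 1. For $1\le i\le n$ let $\nu_i=\rho_im\in\mathscr P_2(X)$ and $V_i=F_i(\rho_i)$, with $F_i$ continuous, strictly increasing and $F_i(0)=0$. Keeping the $V_i$ and the end measures fixed, put*
$$\mathcal L(\tilde\nu)=\sum_{i=1}^n\int V_i\,d\tilde\nu_i+\sum_{i=0}^n\frac{W_2^2(\tilde\nu_i,\tilde\nu_{i+1})}{2\ell_i}.$$
*Assume $\mathcal L(\nu)\le\mathcal L(\tilde\nu)$ whenever $\tilde\nu_1,\dots,\tilde\nu_n\in\mathscr P_c$ have bounded densities.*

*Then $V_i\in\mathrm{Lip}_c$. With $V_0=0$, there are functions $f_0,\dots,f_{n+1}$ such that $(\ell_i(f_i+V_i),\,\ell_if_{i+1})$ is a Kantorovich pair for $(\nu_i,\nu_{i+1})$. On $\operatorname{supp}\nu_i$,*
$$\tfrac12\operatorname{dist}(\cdot,O)^2\le\Lambda:=\sum_jF_j\big(1/m(O)\big)+\sum_j\frac{(\operatorname{diam}O)^2}{2\ell_j}. \tag{2.5}$$

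*Proof.* On $O\times O$ define
$$c(x_0,x_{n+1})=\operatorname*{ess\,inf}_{x_1,\dots,x_n}\Big[\sum_iV_i(x_i)+\sum_i\frac{d^2(x_i,x_{i+1})}{2\ell_i}\Big].$$
Then $c\le\Lambda$, and $c$ is Lipschitz because only points of a fixed bounded set compete. Divide $O\times O$ into small cells, and route the mass of each cell through a bounded set of positive measure of almost minimizing $(x_1,\dots,x_n)$. This shows that $\mathcal L(\nu)$ is at most the optimal transport cost from $\nu_0$ to $\nu_{n+1}$ for $c$. By duality there are Lipschitz $f_0,g_{n+1}$ with $g_{n+1}(y)-f_0(x)\le c(x,y)$ on $O\times O$ and
$$\mathcal L(\nu)\le\int g_{n+1}\,d\nu_{n+1}-\int f_0\,d\nu_0. \tag{2.6}$$

Put $V_{n+1}=0$ and define recursively
$$f_{i+1}(y)=\operatorname*{ess\,inf}_x\Big[(f_i+V_i)(x)+\frac{d^2(x,y)}{2\ell_i}\Big],\qquad g_i(x)=\operatorname*{ess\,sup}_y\Big[(g_{i+1}-V_{i+1})(y)-\frac{d^2(x,y)}{2\ell_i}\Big].$$
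For $f_1$ and $g_n$ we take instead the minimum and the maximum over $O$. These functions are locally Lipschitz with at most quadratic growth. By Fubini's theorem, $g_i-f_i\le V_i$ a.e. for $1\le i\le n$. Consequently $g_{n+1}\le f_{n+1}$ on $O$.

Integrate the definitions against optimal couplings:
$$\int f_{i+1}d\nu_{i+1}-\int(f_i+V_i)d\nu_i\le\frac{W_2^2(\nu_i,\nu_{i+1})}{2\ell_i},\qquad\int(g_{i+1}-V_{i+1})d\nu_{i+1}-\int g_id\nu_i\le\frac{W_2^2(\nu_i,\nu_{i+1})}{2\ell_i}.$$
Summing the first family and comparing with (2.6), we see that it consists of equalities. Summing the first family over indices below $i$ and the second over the others gives $\int V_i\,d\nu_i\le\int(g_i-f_i)\,d\nu_i$. Thus $V_i=g_i-f_i$ where $\rho_i>0$, and $V_i=0$ elsewhere. That is, $V_i=(g_i-f_i)^+$ a.e.

Finally, $f_i\ge\min_Of_0+\frac12\operatorname{dist}(\cdot,O)^2$ and $g_i\le\max_Og_{n+1}\le\min_Of_0+\Lambda$. All assertions follow. ∎

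### 2.4. A midpoint criterion

By Assumption 2.1(a), closed balls of $\mathscr P_2(X)$ are weakly compact. On them $U_N$ is bounded and weakly upper semicontinuous. To see this, write the entropy relative to $e^{-c\,d^2(o,\cdot)}m$ and let $c\downarrow0$.

**Lemma 2.6.** *Suppose that for each $\kappa<K/N$ there is $\theta_0>0$ such that any $\mu_0,\mu_1\in\mathscr P_c$ with bounded densities and $\theta=W_2(\mu_0,\mu_1)<\theta_0$ have a midpoint $\nu$ with*
$$U_N(\mu_0)+U_N(\mu_1)\le2\mathfrak c_\kappa(\theta/2)\,U_N(\nu). \tag{2.7}$$
*Then $\mathrm{CD}^e(K,N)$ holds.*

*Proof.* Every $\mu\in\mathscr P_2(X)$ is a $W_2$-limit of measures in $\mathscr P_c$ with bounded densities along which $U_N$ converges to $U_N(\mu)$. By compactness, (2.7) extends to all pairs with $\theta<\theta_0$.

Now let $\mu_0,\mu_1$ have finite entropy and arbitrary distance $\theta$. For large $n$ put $h=\theta/2n$. Maximize $\sum_iU_N(\nu_i)$ over chains $\mu_0=\nu_{-n},\dots,\nu_n=\mu_1$ with $W_2(\nu_i,\nu_{i+1})\le h$. For a maximizer, the numbers $u_i=U_N(\nu_i)$ satisfy $u_{i-1}+u_{i+1}\le2\mathfrak c_\kappa(h)u_i$. In particular they are positive.

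Put $v_j=u_j+u_{-j}$ and $c_j=\mathfrak c_\kappa(jh)$. The quantity $v_{j+1}c_j-v_jc_{j+1}$ is nonpositive for $j=0$, and nonincreasing as long as $c_j>0$. By induction, $c_j>0$ and $v_j\le c_jv_0$ for all $j\le n$. Hence $\kappa\theta^2<\pi^2$, and (2.7) holds for this pair.

By compactness we may let $\kappa\uparrow K/N$. Iterating the choice of midpoints gives the $\mathrm{CD}^e(K,N)$ inequality at dyadic times. Upper semicontinuity gives it at all times. ∎

## 3. The entropic and the reduced curvature-dimension condition

In this section $X$ satisfies $\mathrm{CD}^e(K,N)$ or $\mathrm{CD}^*(K,N)$.

### 3.1. Comparing the Laplacian with the Jacobian

Put $\kappa=K/N$. In this subsection only, we assume $\operatorname{diam}X<\pi/\sqrt\kappa$ if $\kappa>0$. This is automatic once $(K,N)$ is replaced by $(K',N')$ with $K'<K$ and $N'\ge N$.

Fix $\mu_i=\rho_im\in\mathscr P_c$ and a Kantorovich pair $(\varphi,\psi)$ with contact set $\Gamma$. Put $L=|\nabla\varphi|$. For compact $S$ and $t\in(0,1)$, let $\Gamma_t(S)$ be the compact set of all points $\gamma_t$, where $\gamma$ is a geodesic with $\gamma_0\in S$ and $(\gamma_0,\gamma_1)\in\Gamma$. Set
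$$\Phi_t(L,J)=\big(\sigma_\kappa^{(1-t)}(L)+\sigma_\kappa^{(t)}(L)\,J^{1/N}\big)^N.$$
This function is increasing and strictly concave in $J$.

The following lemma replaces non-branching. We choose the transport whose Jacobian is as uniform as possible, in analogy with Fujishige's lexicographically optimal bases [Fu]. Its parts with different Jacobians then cannot meet. For essentially non-branching spaces, a related Brunn–Minkowski inequality is studied in [MPR].

**Lemma 3.1.** *Let $\pi$ be a measure on $\Gamma$ with first marginal $Jm$ and second marginal at most $m$. If $J>0$ a.e. on the compact set $S$, then*
$$m(\Gamma_t(S))\ge\int_S\Phi_t(L,J)\,dm.$$

*Proof. Step 1: an extremal transport.* For $\varepsilon\in(0,1)$ put $S'=S\cap\{J\ge\varepsilon\}$. Let $\Pi$ be the set of measures on $\Gamma$ with second marginal at most $m$ and first marginal $jm$, where $\varepsilon1_{S'}\le j\le\varepsilon^{-1}1_{S'}$. Reweighting $\pi$ shows that $j=(J\wedge\varepsilon^{-1})1_{S'}$ occurs.

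The set $\Pi$ is weakly compact, and the concave functional $\int_{S'}\Phi_t(L,j)\,dm$ is upper semicontinuous on it. Let $\pi^*$ be a maximizer, with density $j$. By monotone convergence, it suffices to bound this maximum by $m(\Gamma_t(S))$.

*Step 2: the pieces.* Cover the range of $(L,j)$ by finitely many small disjoint rectangles $I_k\times I_k'$. Let $S_k\subset S'$ be their preimages, discarding null sets. By Lemma 2.4(i), every optimal coupling of the marginals of $\pi^*|_{S_k\times X}$ has its lengths in $I_k$.

Apply the curvature-dimension condition to these marginals, after normalization. For a probability density $\rho$, both $U_N(\rho m)$ and $M_N(\rho m)$ lie between $\|\rho\|_\infty^{-1/N}$ and $m(\rho>0)^{1/N}$. We obtain a dynamic optimal coupling $\boldsymbol\pi_k$ of these marginals with $(e_t)_\#\boldsymbol\pi_k=h_km$ and
$$m(h_k>0)\ge\Big(\inf_{I_k}\sigma_\kappa^{(1-t)}\cdot(\sup I_k')^{-1/N}+\inf_{I_k}\sigma_\kappa^{(t)}\Big)^N\int_{S_k}j\,dm. \tag{3.1}$$
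Each $h_km$ is concentrated on $\Gamma_t(S)$. If these measures are mutually singular, we conclude by summing (3.1) and refining the rectangles.

*Step 3: mutual singularity.* Suppose $h_k\wedge h_l\ne0$ for some $k\ne l$. Disintegrating over $e_t$, we find a nonzero measure $\Xi$ on pairs $(\gamma,\gamma')$ with $\gamma_t=\gamma_t'$, whose marginals are at most $\boldsymbol\pi_k$ and $\boldsymbol\pi_l$.

Lemma 2.4 gives $L(\gamma_0)=L(\gamma_0')$ and $(\gamma_0',\gamma_1)\in\Gamma$ for $\Xi$-a.e. pair. The rectangles are disjoint, so $j(\gamma_0)\ne j(\gamma_0')$. After restricting $\Xi$ and possibly exchanging $k$ and $l$, we may assume $j(\gamma_0)\ge j(\gamma_0')+\delta$ for some $\delta>0$. Consider
$$\sum_i(e_0,e_1)_\#\boldsymbol\pi_i+s\big[(\gamma_0',\gamma_1)_\#\Xi-(\gamma_0,\gamma_1)_\#\Xi\big].$$
The second marginal does not depend on $s$. The first density changes by $s$ times a bounded function. It decreases only where $j\ge\varepsilon+\delta$, and increases only where $j\le\varepsilon^{-1}-\delta$. So this measure lies in $\Pi$ for small $s>0$.

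At $s=0$ it is a maximizer, and the derivative of the functional is
$$\int\big[\partial_J\Phi_t(L(\gamma_0),j(\gamma_0'))-\partial_J\Phi_t(L(\gamma_0),j(\gamma_0))\big]\,d\Xi>0.$$
This is a contradiction. ∎

In $\mathbb R^N$ the next estimate is the arithmetic-geometric mean inequality $1+\Delta\varphi/N\ge\det(I+\nabla^2\varphi)^{1/N}$. Its proof uses the comparison of horizontal and vertical derivatives, an idea from [AGS3, Gi].

**Proposition 3.2.** *Let $q$ be an optimal coupling of $\mu_0,\mu_1$. Let $0\le r\in\mathrm{Lip}_c$ vanish a.e. on $\{\rho_0=0\}$. Then*
$$-\mathcal E^-(r,\varphi)\ge N\int\frac{r(x)}{\rho_0(x)}\Big[\mathsf A_\kappa(d)\Big(\frac{\rho_0(x)}{\rho_1(y)}\Big)^{1/N}-\mathsf B_\kappa(d)\Big]dq(x,y). \tag{3.2}$$

*Proof.* The measure $q/\rho_1(y)$ has second marginal at most $m$. Its first marginal has the integrable density $J(x)=\int\rho_0(x)/\rho_1(y)\,dq_x(y)$, which is positive a.e. on $\{\rho_0>0\}$.

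For $\varepsilon>0$ put
$$r_t=\big(Q_t\varphi-Q_t(\varphi-\varepsilon r)\big)/\varepsilon\ge0.$$
For $t\le1$ these functions vanish outside a fixed compact set. If $\gamma$ has its endpoints in $\Gamma$, then $Q_t\varphi(\gamma_t)=\varphi(\gamma_0)+d^2(\gamma_0,\gamma_t)/2t$, and so $r_t(\gamma_t)\ge r(\gamma_0)$. Hence $\{r_t\ge k\}\supset\Gamma_t(\{r\ge k\})$ for $k>0$. Integrating Lemma 3.1 over $k$ gives
$$\int r_t\,dm\ge\int r\,\Phi_t(L,J)\,dm\ge\int r\Big[1+N\big(\sigma_\kappa^{(1-t)}(L)-1+\sigma_\kappa^{(t)}(L)J^{1/N}\big)\Big]dm.$$
Subtract $\int r\,dm$, divide by $t$ and let $t\downarrow0$. By Lemma 2.3(ii),
$$\int\frac{|\nabla(\varphi-\varepsilon r)|^2-|\nabla\varphi|^2}{2\varepsilon}\,dm\ge N\int r\big[\mathsf A_\kappa(L)J^{1/N}-\mathsf B_\kappa(L)\big]dm.$$
Now let $\varepsilon\downarrow0$, apply Jensen's inequality to $J^{1/N}$, and use Lemma 2.4(i). ∎

### 3.2. Equivalence of the two conditions

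The construction of geodesics from extremal midpoints goes back to [Ra], where the idea is credited to Sturm. We penalize the midpoint constraint, which makes the minimizer Lipschitz.

**Proposition 3.3.** *Any $\mu_0,\mu_1\in\mathscr P_c$ have a midpoint $\nu\in\mathscr P_c$ such that, for all $K'<K$ and $N'\ge N$:*

*(i) If $\rho_0,\rho_1$ are bounded, then (2.7) holds with $\kappa=K'/N$.*

*(ii) If all optimal couplings of $\mu_0,\mu_1$ have their lengths in a compact interval $I\subset[0,\operatorname{diam}X]$, then*
$$M_{N'}(\nu)\ge\min_I\sigma^{(1/2)}_{K'/N'}\cdot\big(M_{N'}(\mu_0)+M_{N'}(\mu_1)\big).$$

*Proof.* Put $\theta=W_2(\mu_0,\mu_1)$. For $\lambda\ge1$ let $\nu^\lambda=\rho m\in\mathscr P_2(X)$ minimize
$$\frac1{2\lambda}\int\rho^2dm+W_2^2(\mu_0,\rho m)+W_2^2(\rho m,\mu_1).$$
A minimizer exists by weak compactness. Taking convex variations, we see that Lemma 2.5 applies with $n=1$, $\ell_0=\ell_1=\frac12$ and $V=\rho/\lambda$. So $\rho\in\mathrm{Lip}_c$, with support in a compact set independent of $\lambda$. Moreover, $-\frac12f_1$ and $\frac12(f_1+V)$ are the first members of Kantorovich pairs for $(\nu^\lambda,\mu_0)$ and $(\nu^\lambda,\mu_1)$.

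Let $F\in C^1$ be nondecreasing with $F(0)=0$. By (2.4) and the chain rule,
$$\mathcal E^-(F(\rho),-f_1)+\mathcal E^-(F(\rho),f_1+V)=\lambda\int F'(\rho)\big[D^-V(\nabla(f_1+V))-D^+V(\nabla f_1)\big]dm\ge0.$$
Let $q_i$ be optimal couplings of $(\nu^\lambda,\mu_i)$, and let $\kappa=K'/N'$. Adding two instances of (3.2) gives
$$\sum_{i=0,1}\int\frac{F(\rho(z))}{\rho(z)}\,\mathsf A_\kappa(d)\Big(\frac{\rho(z)}{\rho_i(x)}\Big)^{1/N'}dq_i(z,x)\le\sum_{i=0,1}\int\frac{F(\rho(z))}{\rho(z)}\,\mathsf B_\kappa(d)\,dq_i(z,x). \tag{3.3}$$
By approximation from below, (3.3) holds for every left-continuous nondecreasing $F$ with $F(0)=0$.

Measures in $\mathscr P_c$ with bounded density are dense in the geodesic space $\mathscr P_2(X)$. Hence $\theta_i:=W_2(\nu^\lambda,\mu_i)\to\theta/2$ as $\lambda\to\infty$. Along a subsequence, $\nu^\lambda$ converges to a midpoint $\nu$.

(i) Take $F(r)=r$ and $N'=N$. Jensen's inequality and the convexity properties of $\log\mathsf A$ and $\mathsf B$ give
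$$\sum_i\mathsf A_\kappa(\theta_i)\,U_N(\mu_i)\le U_N(\nu^\lambda)\sum_i\mathsf B_\kappa(\theta_i).$$
Letting $\lambda\to\infty$ proves (i).

(ii) Take $F(r)=r^{1-1/N'}$. Then (3.3) becomes
$$\sum_i\int\mathsf A_\kappa(d)\,\rho_i(x)^{-1/N'}dq_i\le\sum_i\int\mathsf B_\kappa(d)\,\rho(z)^{-1/N'}dq_i.$$
Limits of $q_0$ and $q_1$ glue to an optimal coupling of $\mu_0,\mu_1$ in which $z$ is the midpoint. So these limits have their lengths in $I/2$. Thus, for any neighbourhood $I'$ of $I/2$, the set $E=\{d\notin I'\}$ satisfies $q_i(E)\to0$. By Hölder's inequality,
$$\int_E\rho^{-1/N'}dq_i\le m(\operatorname{supp}\rho)^{1/N'}q_i(E)^{1-1/N'}\to0,$$
and likewise for $\rho_i$. Therefore
$$\min_{I/2}\mathsf A_\kappa\cdot\big(M_{N'}(\mu_0)+M_{N'}(\mu_1)\big)\le2\max_{I/2}\mathsf B_\kappa\cdot M_{N'}(\nu).$$
Both extrema are attained at the same endpoint, which proves (ii).

Finally, as $N'\to\infty$, $M_{N'}(\nu)$ tends to the mass of the absolutely continuous part of $\nu$. So (ii), applied with any admissible $I$, shows $\nu\ll m$. ∎

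**Theorem 3.4.** *The conditions $\mathrm{CD}^e(K,N)$ and $\mathrm{CD}^*(K,N)$ are equivalent.*

*Proof.* Assume either one. Proposition 3.3(i) and Lemma 2.6 give $\mathrm{CD}^e(K,N)$.

For $\mathrm{CD}^*(K,N)$, let $q$ be an optimal coupling of $\mu_0,\mu_1\in\mathscr P_c$. Divide the range of its lengths into finitely many short intervals $I_k$. Let $\mu_0^k,\mu_1^k$ be the marginals of $q|_{\{d\in I_k\}}$. We need not normalize them, since $M_{N'}$ is homogeneous.

By Lemma 2.4(i), all optimal couplings of $\mu_0^k,\mu_1^k$ have their lengths in $I_k$. Passing to a midpoint halves this interval. Iterating Proposition 3.3(ii) therefore yields geodesics with
$$M_{N'}(\mu_t^k)\ge\sigma^{(1-t)}_{K'/N'}(L_k)\,M_{N'}(\mu_0^k)+\sigma^{(t)}_{K'/N'}(L_k)\,M_{N'}(\mu_1^k).$$
Here $L_k=\inf I_k$ if $K'\ge0$, and $L_k=\sup I_k$ otherwise.

By Lemma 2.4, for each $t\in[0,1]$ the measures $\mu_t^k$ are mutually singular. So the geodesic $\mu_t=\sum_k\mu_t^k$ satisfies (2.2) with $K'$ in place of $K$ and with $L_k$ in place of $d$ on $\{d\in I_k\}$.

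Refine the intervals, extract a limit geodesic by the Arzelà–Ascoli theorem, and use upper semicontinuity of $M_{N'}$. Letting $N'\to\infty$ shows $\mu_t\ll m$. Letting $K'\uparrow K$ gives (2.2). ∎

Rajala [Ra, Question 1.5] asked whether Sturm's condition implies that of Lott and Villani. The proof gives a positive answer for $K=0$ and marginals in $\mathscr P_c$. Let $\mathcal{DC}_N$ be the class of continuous convex $U$ with $U(0)=0$ for which $R\mapsto R^NU(R^{-N})$ is convex.

**Corollary 3.5.** *In a $\mathrm{CD}(0,N)$ space in Sturm's sense, any $\mu_0,\mu_1\in\mathscr P_c$ are joined by a geodesic in $\mathscr P_c$ along which $\int U(\rho_t)\,dm$ is convex for all $U\in\mathcal{DC}_N$ simultaneously.*

*Proof.* Put $F(r)=rU'_-(r)-U(r)$. Convexity in $R$ gives
$$\frac{U(\rho_i)}{\rho_i}\ge\frac{U(\rho)}\rho-N\,\frac{F(\rho)}\rho\Big[\Big(\frac\rho{\rho_i}\Big)^{1/N}-1\Big].$$
So (3.3), with $K'\uparrow0$, yields $2\int U(\rho)\,dm\le\sum_i\int U(\rho_i)\,dm$. This passes to $\nu$ by lower semicontinuity. Since $\nu$ does not depend on $U$, we may iterate. ∎

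## 4. Equivalence of $\mathrm{CD}^e(K,N)$ and the Bochner inequality

For $a,b>0$ we write $k=(a^2+ab+b^2)/3$. We shall use the identity
$$Kkx^2-N(b-a)^2=N\Big[2ab\Big(1+\frac{Kx^2}{6N}\Big)-(a^2+b^2)\Big(1-\frac{Kx^2}{3N}\Big)\Big]. \tag{4.1}$$

### 4.1. From $\mathrm{CD}^e(K,N)$ to $\mathrm{BE}_2(K,N)$ and $\mathrm{BL}(K,N)$

**Theorem 4.1** (Bochner inequality). *$\mathrm{CD}^e(K,N)$ implies $\mathrm{BE}_2(K,N)$.*

*Proof.* Let $\kappa<K/N$ and $Y=(\rho_0(x)/\rho_1(y))^{1/N}$. Apply (3.2) with $r=\rho_0$, and apply it to the reversed pair $(-\psi,-\varphi)$ with $r=\rho_1$. The left side of (1.2) is then at least
$$N\int\big[(a^2Y+b^2Y^{-1})\,\mathsf A_\kappa(d)-(a^2+b^2)\,\mathsf B_\kappa(d)\big]dq.$$
Use $a^2Y+b^2Y^{-1}\ge2ab$, (2.1) and (4.1), and let $\kappa\uparrow K/N$. ∎

The next proof adapts Brezis's criterion for a convex set to be invariant under a gradient flow [Br, Ch. IV]. The point is that the projection onto our convex set produces a Kantorovich pair.

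**Theorem 4.2** (Expansion bound). *$\mathrm{BE}_2(K,N)$ implies $\mathrm{EX}(K,N)$. The latter implies $\operatorname{Lip}(H_tf)\le e^{-Kt}\operatorname{Lip}(f)$ for Lipschitz $f\in L^2$.*

*Proof.* Put $a=\sqrt s$ and $b=\sqrt t$, so that $\tau=2k$. The gradient flow of $\Psi(u,v)=a^2\mathrm{Ch}(u)+b^2\mathrm{Ch}(v)$ sends $(f,g)$ to $(H_sf,H_tg)$ at time 1.

For continuous $c$, let $\mathcal K(c)\subset L^2\times L^2$ be the closed set of pairs $(u,v)$ with $v(y)-u(x)\le c(x,y)$ a.e. Such an inequality holds on all of $X'\times X'$ for a set $X'$ of full measure. Indeed, take those $x$ for which $(x,u(x),v(x))$ lies in the support of $(\mathrm{id},u,v)_\#m$. So it may be integrated against any measure with $L^2$ marginals.

Fix $\alpha>0$ and $C\ge0$, and put
$$c=\tfrac\alpha2d^2+C,\qquad\dot c=\alpha\big(N(b-a)^2-Kk\,d^2\big).$$

*Step 1: projecting a Lipschitz pair.* Let $u,v\in\mathrm{Lip}_c$. Minimize
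$$\int\big(c(x,y)+u(x)-v(y)\big)d\pi+\tfrac12\|\rho_0\|^2+\tfrac12\|\rho_1\|^2$$
over finite measures $\pi\ge0$ with marginals $\rho_0m,\rho_1m$. Restricting $\pi$ to the bounded set $\{c+u-v<0\}$ does not increase this expression. Hence a compactly supported minimizer exists.

Put $\tilde u=u+\rho_0$ and $\tilde v=v-\rho_1$. Adding small product measures to $\pi$ shows $(\tilde u,\tilde v)\in\mathcal K(c)$. Rescaling $\pi$ shows $\int(c+\tilde u-\tilde v)\,d\pi=0$. With $X'$ as above for $(\tilde u,\tilde v)$, define the bounded Lipschitz functions
$$\varphi=u\vee\sup_{y\in X'}\big[\tilde v(y)-c(\cdot,y)\big],\qquad\psi=v\wedge\inf_{x\in X}\big[\varphi(x)+c(x,\cdot)\big].$$
Then $u\le\varphi\le\tilde u$ and $\tilde v\le\psi\le v$ a.e., and $\psi(y)-\varphi(x)\le c(x,y)$ everywhere. In the identity
$$0=\int(c+\varphi-\psi)\,d\pi+\int(\tilde u-\varphi)\rho_0\,dm+\int(\psi-\tilde v)\rho_1\,dm$$
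all integrands are nonnegative, so they vanish. Thus $\tilde u=\varphi$ where $\rho_0>0$. The same holds where $\rho_0=0$, since there $u=\tilde u$. Likewise $\tilde v=\psi$.

It follows that $\rho_0,\rho_1\in\mathrm{Lip}_c$. If $\pi\neq0$, then $(\varphi/\alpha,\psi/\alpha)$ is a Kantorovich pair for the normalized marginals. By (2.4) and (1.2),
$$\Psi(\varphi,\psi)-\Psi(u,v)\le a^2\mathcal E^-(\rho_0,\varphi)-b^2\mathcal E^+(\rho_1,\psi)\le\int\dot c\,d\pi. \tag{4.2}$$
This is trivial if $\pi=0$.

*Step 2: one implicit Euler step.* Let $h>0$, $z_0\in\mathcal K(c-h\dot c)$ and $z=(I+h\,\partial\Psi)^{-1}z_0$. We claim that $z\in\mathcal K(c)$.

Choose $z_n\in\mathrm{Lip}_c\times\mathrm{Lip}_c$, $n\ge1$, with $z_n\to z$ and $\Psi(z_n)\to\Psi(z)$. Step 1 gives $w_n\in\mathcal K(c)$ and $\pi_n$, with $z_n-w_n=(-\rho_0^n,\rho_1^n)$. Then
$$\langle w_n,z_n-w_n\rangle=\int c\,d\pi_n,\qquad\langle z_0,z_n-w_n\rangle\le\int(c-h\dot c)\,d\pi_n.$$
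By (4.2) and the inclusion $z_0-z\in h\,\partial\Psi(z)$,
$$\langle z_0-w_n,z_n-w_n\rangle\le h\big(\Psi(z_n)-\Psi(w_n)\big)\le\langle z_0-z,z-w_n\rangle+o(1).$$
Hence $\|z-w_n\|^2\le o(1)(1+\|z-w_n\|)$. So $w_n\to z$, which proves the claim.

*Step 3: iteration.* Take $h=1/n$ and start from $\alpha_0=1$, $C_0=C$. By Step 2, the $j$-th Euler iterate of $(f,g)$ lies in $\mathcal K(\frac12\alpha_jd^2+C_j)$, where
$$\alpha_{j+1}=\frac{\alpha_j}{1+hK\tau},\qquad C_{j+1}=C_j+h\,\alpha_{j+1}N(b-a)^2.$$
Taking $j=n\to\infty$ gives (1.3).

Finally, let $f$ be $l$-Lipschitz. Then $f(y)-f(x)\le d^2/2\varepsilon+\varepsilon l^2/2$. By homogeneity, (1.3) gives $H_tf(y)-H_tf(x)\le e^{-2Kt}d^2/2\varepsilon+\varepsilon l^2/2$. Optimize over rational $\varepsilon>0$. ∎

Put $\Theta(t)=N(1-e^{-2Kt})/(8Kt^2)$. Then (1.4) is equivalent to
$$\tfrac12e^{2Kt}|\nabla H_tf|_w^2+\beta\,\Delta H_tf-\beta^2\Theta(t)\le\tfrac12w\quad\text{a.e., for all }\beta\in\mathbb R. \tag{4.3}$$
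By Lemma 2.3(ii) and $L^2$ contractivity, the functions $\frac12w$ occurring here are exactly the weak limit points of $(H_tf-H_tQ_\varepsilon f)/\varepsilon$.

**Theorem 4.3** (Gradient estimate). *$\mathrm{EX}(K,N)$ implies $\mathrm{BL}(K,N)$.*

*Proof.* Apply (1.3) to the pair $(\varepsilon f,\varepsilon Q_\varepsilon f)$ with $s=t-\beta\varepsilon$. All functions involved are uniformly bounded and equi-Lipschitz. With $\varepsilon'=\varepsilon e^{K\tau}$ we get
$$H_tQ_\varepsilon f\le Q_{\varepsilon'}H_sf+\varepsilon\beta^2\Theta(t)+o(\varepsilon).$$
Therefore
$$\frac{H_tf-H_tQ_\varepsilon f}\varepsilon\ge\frac{H_tf-H_sf}\varepsilon+e^{K\tau}\,\frac{H_sf-Q_{\varepsilon'}H_sf}{\varepsilon'}-\beta^2\Theta(t)-o(1).$$
The first term on the right tends to $\beta\Delta H_tf$ in $L^2$, and $\tau\to2t$. Integrate against a bounded compactly supported $g\ge0$ and use Lemma 2.3(i). This gives (4.3). ∎

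### 4.2. From $\mathrm{BL}(K,N)$ to $\mathrm{CD}^e(K,N)$

**Proposition 4.4.** *$\mathrm{BL}(K,N)$ implies $\mathrm{BE}_2(K,N)$.*

*Proof.* Take the Kantorovich pair bounded and globally admissible, and subtract a constant so that $\varphi\le0$. Let $f=\chi\varphi$, where $\chi\in\mathrm{Lip}_c$, $0\le\chi\le1$ and $\chi=1$ on $\operatorname{supp}\mu_0$. Let $g=Q_1f$. Then $f,g\in\mathrm{Lip}_c$ agree with $\varphi,\psi$ on the respective supports.

The map $Z(s,t)=H_tQ_sf$ is locally Lipschitz from $[0,1]\times(0,\infty)$ to $L^2$, hence differentiable a.e. At a point of differentiability we have $\partial_tZ=\Delta Z$. Since $Q_{s+\varepsilon}=Q_\varepsilon Q_s$, we may apply $\mathrm{BL}(K,N)$ there to $Q_sf$, with $\frac12w=-\partial_sZ$. By $L^\infty$ contractivity, $\partial_sZ$ is uniformly bounded. So (1.4) bounds $|\nabla Z|_w$ and $|\Delta Z|$, locally uniformly in $t>0$.

For $h>0$ put $t(s)=h(a+(b-a)s)^2$ and $u_s=Z(s,t(s))$. By Fubini's theorem, for a.e. $h$ the map $Z$ is differentiable at $(s,t(s))$ for a.e. $s$. Fix such an $h$. By Assumption 2.1(c), $u$ is jointly Lipschitz in $(s,x)$. Inequality (4.3) with $\beta=t'(s)$ gives
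$$\partial_su_s+\tfrac12e^{2Kt(s)}|\nabla u_s|_w^2\le\Theta(t(s))\,t'(s)^2. \tag{4.4}$$
We claim that for all $x,y$,
$$u_1(y)-u_0(x)\le\frac{d^2(x,y)}{2T}+\int_0^1\Theta(t)\,t'^2\,ds,\qquad T=\int_0^1e^{2Kt(s)}ds. \tag{4.5}$$

After subtracting a function of $s$ and changing time, (4.4) becomes $\partial_su+\frac12|\nabla u|_w^2\le0$ on $[0,T]$. Mollification in $s$ preserves this inequality, so we may assume that $\partial_su$ is continuous.

Assumption 2.1(c) localizes. Indeed, if $v$ is Lipschitz and $|\nabla v|_w\le l$ on $B_r(x)$ with $l>0$, apply it to
$$\big(\min\{v-v(x)+lr/2,\ l(r-d(\cdot,x))\}\big)^+$$
to see that $v$ is $l$-Lipschitz near $x$. Hence $\partial_su+\frac12|\nabla u|^2\le0$ holds everywhere. Integrating along a geodesic from $x$ to $y$ proves (4.5).

Now $T=1+2Kkh+O(h^2)$ and $\Theta(t)t'^2=hN(b-a)^2+O(h^2)$. Integrate (4.5) against an optimal coupling:
$$\int(H_{hb^2}g-g)\rho_1\,dm-\int(H_{ha^2}f-f)\rho_0\,dm\le h\big(N(b-a)^2-Kk\,W_2^2(\mu_0,\mu_1)\big)+O(h^2).$$
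Testing (2.3) with $g+\varepsilon\rho_1$ and with $f-\varepsilon\rho_0$ gives
$$\liminf_{t\downarrow0}\frac1t\int(H_tg-g)\rho_1\,dm\ge-\mathcal E^+(\rho_1,g),\qquad\limsup_{t\downarrow0}\frac1t\int(H_tf-f)\rho_0\,dm\le-\mathcal E^-(\rho_0,f).$$
Dividing by $h$ and letting $h\downarrow0$ proves (1.2). ∎

The action estimates of [AGS4, EKS] regularize a geodesic by the linear heat flow, which is not available here. We double the variables instead: we minimize over two measures and two times, and show that one of the times is pushed to $\frac12$. The argument is modelled on the principle that a function with monotone subdifferential is convex [CJT].

**Theorem 4.5.** *$\mathrm{BE}_2(K,N)$ implies $\mathrm{CD}^e(K,N)$.*

*Proof.* We verify the hypothesis of Lemma 2.6. Fix $\kappa<K/N$. By (2.1) there is $\theta_0>0$ with $|\kappa|\theta_0^2\le1$ and
$$\mathsf A_\kappa(x)\le1+\frac{Kx^2}{6N},\qquad\mathsf B_\kappa(x)\ge1-\frac{Kx^2}{3N}\qquad(0\le x\le\theta_0). \tag{4.6}$$
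Let $\mu_0,\mu_1\in\mathscr P_c$ have bounded densities and distance $\theta<\theta_0$. Fix $\delta>0$.

We let $\eta\downarrow0$ and put $\lambda=\eta^{-1/2}$. The number $\varepsilon=\varepsilon(\eta)\in(0,\eta)$ is chosen in Step 2. Constants $C$ do not depend on $\eta$ or $\varepsilon$.

*Step 1: the functional.* Define
$$\mathrm{Ent}_\varepsilon(\rho m)=\int\big[(\rho+\varepsilon)\log(\rho+\varepsilon)-\varepsilon\log\varepsilon\big]dm=1+\log\varepsilon+\int\!\!\int_0^{\rho}\log(1+r/\varepsilon)\,dr\,dm,$$
with value $+\infty$ on measures that are not absolutely continuous. This functional is weakly lower semicontinuous and at least $\mathrm{Ent}$. Also $\mathrm{Ent}_\varepsilon(\mu_i)\to\mathrm{Ent}(\mu_i)$.

The variables are $\nu_1,\nu_2\in\mathscr P_2(X)$, $s\in[\eta,\frac12-\eta]$ and $t\in[\frac12+\eta,1-\eta]$. Put $\nu_0=\mu_0$, $\nu_3=\mu_1$ and
$$\ell=t-s,\qquad(\ell_0,\ell_1,\ell_2)=(s,\ell,1-t),\qquad\theta^{(i)}=W_2(\nu_i,\nu_{i+1}).$$
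Let $u$ solve $u''=-\kappa\theta^2u$ with
$$u(s)=a:=e^{-\mathrm{Ent}_\varepsilon(\nu_1)/N},\qquad u(t)=b:=e^{-\mathrm{Ent}_\varepsilon(\nu_2)/N}.$$
Thus
$$u(\tfrac12)=\sigma_\kappa^{((t-1/2)/\ell)}(\theta\ell)\,a+\sigma_\kappa^{((1/2-s)/\ell)}(\theta\ell)\,b. \tag{4.7}$$
We minimize
$$\mathcal F=-N\log u(\tfrac12)+\eta^2\big(\mathrm{Ent}_\varepsilon(\nu_1)+\mathrm{Ent}_\varepsilon(\nu_2)\big)+\delta\ell+\lambda\mathcal P,$$
where
$$\mathcal P=\sum_{i=0}^2\frac{(\theta^{(i)})^2}{2\ell_i}-\frac{\theta^2}2\ \ge\ \sum_{i=0}^2\frac{(\theta^{(i)}-\theta\ell_i)^2}{2\ell_i}. \tag{4.8}$$
The inequality in (4.8) follows from $\sum_i\theta^{(i)}\ge\theta$. A minimizer exists by weak compactness, and it has $a,b>0$. From now on all symbols refer to it.

The competitor $(\mu_0,\mu_1,\eta,1-\eta)$ shows that
$$\mathcal F\le-N\log\bar u+\delta+o(1),\qquad\bar u:=\sigma_\kappa^{(1/2)}(\theta)\big(U_N(\mu_0)+U_N(\mu_1)\big).$$
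Assumption 2.1(a) gives $\mathrm{Ent}_\varepsilon(\nu_i)\ge-C(1+\mathcal P)$, so $\mathcal F\ge\lambda\mathcal P-C(1+\mathcal P)$. Hence
$$\mathcal P\to0,\qquad a,b\le C,\qquad\liminf_{\eta\downarrow0}u(\tfrac12)\ge e^{-\delta/N}\bar u. \tag{4.9}$$

*Step 2: varying the measures.* Let $\alpha_1,\alpha_2$ be the partial derivatives of $-N\log u(\frac12)$ with respect to $\mathrm{Ent}_\varepsilon(\nu_1)$ and $\mathrm{Ent}_\varepsilon(\nu_2)$. They are positive with sum 1. Write $\nu_i=\rho_im$. Convex variations show that Lemma 2.5 applies with $n=2$ and
$$V_i=\lambda^{-1}(\alpha_i+\eta^2)\log(1+\rho_i/\varepsilon).$$
So $\rho_1,\rho_2\in\mathrm{Lip}_c$. By (2.5), all four measures are supported in $B_R(o)$, where $R^2=C(\eta^{-1}+\log\varepsilon^{-1})$.

Put $\varphi=f_1+V_1$, $\psi=f_2$, and
$$p_1=\mathcal E^-(\rho_1,\varphi),\qquad p_2=\mathcal E^+(\rho_2,\psi).$$
Since $(\ell\varphi,\ell\psi)$ is a Kantorovich pair for $(\nu_1,\nu_2)$, inequality (1.2) gives
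$$b^2p_2-a^2p_1\ge\big(Kk\,(\theta^{(1)})^2-N(b-a)^2\big)/\ell. \tag{4.10}$$

By Lemma 2.4(i), (2.4) and the chain rule,
$$\frac\lambda2\Big[\Big(\frac{\theta^{(1)}}{\ell_1}\Big)^2-\Big(\frac{\theta^{(0)}}{\ell_0}\Big)^2\Big]=\frac\lambda2\int\big(|\nabla\varphi|^2-|\nabla f_1|^2\big)d\nu_1\le\lambda\int D^-V_1(\nabla\varphi)\,d\nu_1=(\alpha_1+\eta^2)p_1-\lambda\varepsilon\,\mathcal E^-(V_1,\varphi).$$
Lemma 2.4(i) also gives $|\nabla f_1|,|\nabla\varphi|\le2R/\eta$ a.e. on $\{\rho_1>0\}$. So the last term is at most $8\lambda\varepsilon R^2\eta^{-2}m(B_R(o))$ in absolute value.

For every $c>0$ we have $m(B_R(o))=O(e^{cR^2})$. Hence this bound tends to 0 as $\varepsilon\downarrow0$ with $\eta$ fixed. We choose $\varepsilon(\eta)$ so that it is at most $\eta$. Arguing in the same way at $\nu_2$, with the left inequality in (2.4), we obtain
$$\frac\lambda2\Big[\Big(\frac{\theta^{(1)}}{\ell_1}\Big)^2-\Big(\frac{\theta^{(0)}}{\ell_0}\Big)^2\Big]\le(\alpha_1+\eta^2)p_1+\eta,\qquad\frac\lambda2\Big[\Big(\frac{\theta^{(2)}}{\ell_2}\Big)^2-\Big(\frac{\theta^{(1)}}{\ell_1}\Big)^2\Big]\ge(\alpha_2+\eta^2)p_2-\eta. \tag{4.11}$$

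*Step 3: varying the times.* We claim that $s=\frac12-\eta$ or $t=\frac12+\eta$ when $\eta$ is small. Suppose not. Then $\partial_s\mathcal F\ge0$ and $\partial_t\mathcal F\le0$.

With $\mathsf A=\mathsf A_\kappa(\theta\ell)$ and $\mathsf B=\mathsf B_\kappa(\theta\ell)$, put
$$\bar p_1=-N\frac{u'(s)}{u(s)}=\frac N\ell\Big(\mathsf B-\mathsf A\,\frac ba\Big)\le\frac C\eta,\qquad\bar p_2=-N\frac{u'(t)}{u(t)}=\frac N\ell\Big(\mathsf A\,\frac ab-\mathsf B\Big)\ge-\frac C\eta.$$
The value $u(\frac12)$ does not change when $(s,a)$ or $(t,b)$ slides along the graph of $u$. So the derivatives of $-N\log u(\frac12)$ in $s$ and $t$ are $-\alpha_1\bar p_1$ and $-\alpha_2\bar p_2$. The left sides in (4.11) are $\lambda\partial_s\mathcal P$ and $\lambda\partial_t\mathcal P$. Therefore
$$(\alpha_1+\eta^2)p_1\ge\alpha_1\bar p_1+\delta-\eta,\qquad(\alpha_2+\eta^2)p_2\le\alpha_2\bar p_2-\delta+\eta.$$
For small $\eta$ this gives $p_1\ge\bar p_1+\delta/2$ and $p_2\le\bar p_2-\delta/2$.

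On the other hand, (4.6) and (4.1) give
$$b^2\bar p_2-a^2\bar p_1=\frac N\ell\big(2ab\,\mathsf A-(a^2+b^2)\mathsf B\big)\le\big(Kk\,\theta^2\ell^2-N(b-a)^2\big)/\ell.$$
Subtract (4.10), and use $k\le\frac12(a^2+b^2)$ and (4.8):
$$\frac\delta2(a^2+b^2)\le Kk\Big(\theta^2\ell-\frac{(\theta^{(1)})^2}\ell\Big)\le|K|\,(a^2+b^2)\big(\mathcal P+\theta\sqrt{2\mathcal P}\big).$$
This contradicts $\mathcal P\to0$ and proves the claim.

*Step 4: conclusion.* Pass to a subsequence along which $s,t$ converge and $\nu_1,\nu_2$ converge weakly. By symmetry we may assume $s=\frac12-\eta$. By (4.8), the limit of $\nu_1$ is a midpoint of $\mu_0,\mu_1$.

If $t\to\frac12$, the limit of $\nu_2$ is a midpoint too, and the sum of the coefficients in (4.7) tends to 1. Otherwise these coefficients tend to 1 and 0. Since $a\le U_N(\nu_1)$ and $b\le U_N(\nu_2)$, in both cases (4.9) yields
$$\max\{U_N(\nu):\nu\text{ is a midpoint of }\mu_0,\mu_1\}\ge e^{-\delta/N}\bar u.$$
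Letting $\delta\downarrow0$ gives (2.7). ∎

*Proof of Theorem 5.* Theorem 3.4 gives (1)⇔(2). Proposition 2.2 and Theorems 4.1–4.3 give (2)⇒(3)⇒(4)⇒(5). Proposition 4.4 and Theorem 4.5 give (5)⇒(3)⇒(2). ∎
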